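\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{conv}[Theorem]{Convention}
\newtheorem{exmp}[Theorem]{Example}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Foldings, mapping tori and the membership problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping torus of a fully irreducible injective endomorphism of a free group has solvable uniform subgroup membership problem. When the mapping torus is word-hyperbolic, presentations of its finitely generated subgroups can also be computed. The main tool is a tameness theorem: the convex core of a finitely generated subgroup consists, coarsely, of a finite part and finitely many periodic ends.
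\end{abstract}

\maketitle

\section{Introduction}

Stallings~\cite{St} showed that a finitely generated subgroup of a free group can be understood by folding a wedge of labelled circles. Kapovich, Weidmann and Myasnikov~\cite{KWM} extended this procedure to graphs of groups with Noetherian edge groups, and observed that for an ascending HNN-extension of a free group it may run forever. In this paper we study the infinite graphs that take the place of a finite folded graph for such extensions. We show that in the irreducible hyperbolic case they are eventually periodic, so that an algorithm can still work with them.

A finitely generated group $G$ has \emph{solvable uniform membership problem} if one can decide, from words $h_1,\dots,h_r,g$ in its generators, whether $g\in\langle h_1,\dots,h_r\rangle$. It is \emph{effectively coherent} if one can compute from $h_1,\dots,h_r$ a finite presentation of $\langle h_1,\dots,h_r\rangle$. The \emph{mapping torus} of an injective endomorphism $\phi$ of a free group $F$ of finite rank is
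\[
M_\phi=\langle\, F,t \mid t^{-1}wt=\phi(w),\ w\in F\,\rangle .
\]
The endomorphism is \emph{fully irreducible} if no positive power of it maps a proper nontrivial free factor into a conjugate of itself. This is the analogue of being pseudo-Anosov, and it is the generic case among automorphisms~\cite{Ri}.

The membership problem for mapping tori of free and surface groups is singled out in~\cite{KWM} as a basic unsolved case. Friedl and Wilton~\cite{FW} have since solved it for all compact 3-manifold groups, which takes care of surfaces. For free groups, Feighn and Handel~\cite{FH} proved that $M_\phi$ is coherent, but their folding argument gives no way to recognize that the final presentation has been reached. Linton~\cite{Li} recently recorded both membership and effective coherence for the groups $M_\phi$ as open problems. Our main result is the following.

\begin{Theorem}\label{A}
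Let $F$ be a free group of finite rank at least two. Let $\phi:F\to F$ be a fully irreducible injective endomorphism such that $G=M_\phi$ is word-hyperbolic. Then $G$ has solvable uniform membership problem and is effectively coherent.
\end{Theorem}

\begin{cor}
The mapping torus of every fully irreducible injective endomorphism of a free group of finite rank at least two has solvable uniform membership problem.
\end{cor}

\begin{proof}
Suppose $M_\phi$ is not hyperbolic. Then $\phi$ is an automorphism~\cite{Mu1} and has a nontrivial periodic conjugacy class~\cite{Br}. By~\cite[Theorem~4.1]{BH} it is induced by a homeomorphism of a compact surface. So $M_\phi$ is a compact 3-manifold group, and~\cite{FW} applies.
\end{proof}

For a closed hyperbolic 3-manifold the membership problem is solved by means of the Tameness Theorem~\cite{Ag1,CG} and Canary's Covering Theorem~\cite{Ca}. Together they say that a finitely generated subgroup is quasiconvex or a virtual fibre. We prove a counterpart for mapping tori of free groups.

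Call a finitely generated subgroup $A$ of a group $Q$ a \emph{semi-fibre} if $Q=\langle A,s\rangle$, where $sAs^{-1}\le A$ and $\langle s\rangle$ is an infinite cyclic group meeting $A$ trivially. Thus $Q$ is an ascending HNN-extension of $A$, and fibres are included as the case $sAs^{-1}=A$. A \emph{virtual semi-fibre} is a semi-fibre of a subgroup of finite index. Convex cores and periodic ends are defined in Section~\ref{s:prelim}.

\begin{Theorem}\label{B}
Let $G$ be as in Theorem~\ref{A} and let $H\le G$ be finitely generated.
\begin{enumerate}
\item Every sufficiently large neighbourhood of the convex core of $H$ is the union of a finite set and finitely many disjoint periodic ends of the Schreier graph of $H$.
\item If $H$ has infinite index, then $H$ is quasiconvex if and only if it contains no virtual semi-fibre of $G$.
\end{enumerate}
\end{Theorem}

A subgroup tameness theorem for these groups was proposed at a 2023 AIM workshop and by Abdenbi and Wise~\cite[Problem~1.5]{AW}. In the form stated in~\cite[Conjecture~1.3]{Li}, it predicts that $H$ is quasiconvex or is \emph{itself} a virtual semi-fibre. That form is too strong, and Theorem~\ref{B} provides the correct one.

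\begin{exmp}
Let $\phi$ be fully irreducible and not surjective, so that $G=M_\phi$ is hyperbolic~\cite{Mu1}. The semi-fibre $A=\phi(F)$ has infinite index in $F$. By M.~Hall's theorem there is $u\in F$ with $\langle A,u\rangle=A\ast\langle u\rangle$. Put $s=tu$ and $H=\langle A,s\rangle$.

Since $s^{-1}Fs=u^{-1}Au$, we have $\langle A,s^{-1}Fs\rangle=A\ast s^{-1}Fs$. By induction the groups $s^{-n}As^n$ generate their free product, so $H=A\ast\langle s\rangle$ is free. Hence $H$ has infinite index, and it is not quasiconvex by Theorem~\ref{B}.

Suppose $H$ were a semi-fibre of a finite index subgroup $G'$. Then some nonzero homomorphism $G'\to\Z$ would kill $H$. Choose $m\ge1$ with $t^m\in G'$. The homomorphism kills $\bigcup_j t^{mj}At^{-mj}$, which is the kernel of the exponent sum in $t$. So it is a nonzero multiple of that exponent sum, and it cannot kill $s$.
\end{exmp}

For reducible automorphisms, finitely generated subgroups can be far more distorted than any semi-fibre~\cite{BDR}. Nevertheless semi-fibres are still the only source of distortion. By a \emph{sub-mapping torus} of $F\rtimes\Z$ we mean a subgroup $P\rtimes\langle\tau\rangle$ with $1\ne P\le F$ finitely generated and $\tau\notin F$.

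\begin{Theorem}\label{C}
Let $G=F\rtimes\Z$ be word-hyperbolic, with $F$ free of finite rank, and let $H\le G$ be finitely generated. Then $H$ fails to be quasiconvex if and only if there is a sub-mapping torus $Q$ such that $H\cap Q$ has infinite index in $Q$ and contains a virtual semi-fibre of $Q$.
\end{Theorem}

We make no claim about the membership problem in the reducible case, and we give no complexity bounds.

The closest earlier results are of two kinds. For fully irreducible hyperbolic automorphisms, finitely generated subgroups of infinite index \emph{in the fibre} are known to be quasiconvex~\cite{Mi2,MR,DT}. Linton~\cite{Li} proved that finitely generated subgroups of infinite index in a group $G$ as in Theorem~\ref{A} are locally quasiconvex \emph{in their own word metrics}. Neither result describes how a general subgroup sits in $G$.

Our proof has three steps. First we bound the number of places at which a suitable finite graph fails to be $\phi$-invariant. This uses a variant of the invariant graph pairs of Feighn and Handel~\cite{FH}. Second, we follow a word that reproduces itself under $\phi$, as a leaf segment of an attracting lamination does~\cite{BFH}. A counting argument turns almost invariance under $\phi$ into almost invariance under a whole sub-mapping torus, and Mitra's ladders~\cite{Mi1} then locate the convex core. Third, we find two identical cross-sections of an end, as in Canary's theorem~\cite{Ca}. The algorithm searches for a locally convex graph, as is done for quasiconvex subgroups in~\cite{Ka,KMW}, but we allow this graph to be infinite.

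\section{Mapping tori, subgroups and Schreier graphs}\label{s:prelim}

\begin{conv}[Graph notations]
Edges of graphs are oriented and labelled by generators of a group. A graph is \emph{folded} if distinct edges with the same label have distinct origins and distinct termini. In a folded graph, $zw$ denotes the end of the path from $z$ labelled $w$, when this path exists. A \emph{line} is a bi-infinite reduced edge-path.

The \emph{Schreier graph} of $H\le G$ has vertex set $\Omega=H\backslash G$ and base vertex $x_0=H$. A \emph{boundary edge} of a set of vertices is an edge with exactly one end in the set. If $G$ is hyperbolic, the \emph{convex core} of $H$ consists of $x_0$ and the images in $\Omega$ of all geodesic lines of $G$ with both ends in the limit set of $H$. It is finite if and only if $H$ is quasiconvex.

A finite graph is \emph{thick} if all its vertices have degree at least two and no component is a circle. The \emph{thick core} of a finite graph is its largest thick subgraph. A thick graph is divided by its vertices of degree at least three into \emph{arcs}. The \emph{reduced rank} $\rr(S)$ of a finite graph $S$ is the sum of $\max(0,-\chi)$ over its components. It is unchanged by passing to the thick core, and it drops by at most one when an edge is deleted.
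\end{conv}

\begin{Lemma}\label{arcs}
Let $S_0\subseteq S$ be thick graphs. Deleting the interior of an arc of $S$ lowers $\rr(S)$ by exactly one. At most $3(\rr(S)-\rr(S_0))$ arcs of $S$ are not contained in $S_0$.
\end{Lemma}

\begin{proof}
The deletion raises $\chi$ by one and creates no tree component, which gives the first claim. For a thick graph, $\rr$ is the sum of $(\deg v-2)/2$ over the vertices. Suppose a vertex $v$ has degree at least three in $S$, and that $k$ of the half-edges at $v$ lie outside $S_0$. Then $v$ contributes $k/2$ to $\rr(S)-\rr(S_0)$ if $v\in S_0$, and $(k-2)/2\ge k/6$ otherwise. Each arc outside $S_0$ accounts for two such half-edges.
\end{proof}

\begin{defn}[Periodic end]
Let $W$ be a set of vertices in a locally finite labelled graph, partitioned into finite \emph{blocks} $W_0,W_1,\dots$. We identify $W$ with the subgraph it spans. We call $W$ a \emph{periodic end} if:
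\begin{enumerate}
\item edges of $W$ join equal or consecutive blocks, and all boundary edges of $W$ meet $W_0$;
\item there is a label-preserving isomorphism $\theta:W\to W\setminus W_0$, the \emph{shift}, with $\theta(W_n)=W_{n+1}$.
\end{enumerate}
A graph is \emph{eventually periodic} if all but finitely many of its vertices lie in finitely many disjoint periodic ends. Such a graph is specified by a finite amount of data.
\end{defn}

\begin{defn}[Narrow set]
Let a group $Q$ act on $\Omega$ on the right. A set $X\subseteq\Omega$ is \emph{$Q$-narrow} if it is the pointwise limit of finite sets $X_k$ such that
\[
\sup_k|X_kq\setminus X_k|<\infty\qquad\text{for every } q\in Q .
\]
Since the $X_k$ are finite, $|X_kq\setminus X_k|=|X_kq^{-1}\setminus X_k|$. So the elements $q$ satisfying this condition form a subgroup, and it suffices to check it on generators. For finitely generated $Q$ it says that the number of boundary edges of $X_k$ is bounded.
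\end{defn}

We will use the following known facts.

\begin{Proposition}\label{facts}
Let $F$ be free of finite rank and let $G=M_\phi$.
\begin{enumerate}
\item Every finitely generated subgroup of $G$ is free or is an HNN-extension of a finitely generated free group over a free factor. In particular it is finitely presented, and if it is nontrivial then its Euler characteristic is nonpositive.
\item If $\phi$ is an automorphism and $G$ is hyperbolic, then there is $m\ge1$ such that $10|w|\le\max(|\phi^m(w)|,|\phi^{-m}(w)|)$ for all $w\in F$.
\item If $G$ is as in Theorem~\ref{A}, then every subgroup of $G$ which is a mapping torus of a nontrivial finitely generated free group has finite index.
\item If $G$ is as in Theorem~\ref{A}, then $G$ has a subgroup of finite index of the form $F'\rtimes\Z$ with $F'$ free of finite rank.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (1), (2) and (3) see \cite{FH}, \cite{Br} and \cite{Mu2} respectively. Part (4) needs comment only if $\phi$ is not surjective. The group $G$ is cubulated~\cite{HW}, hence virtually special~\cite{Ag2}, and its first $L^2$-Betti number vanishes~\cite{Lu}. By~\cite{Ki} some subgroup of finite index maps onto $\Z$ with finitely generated kernel. The kernel is finitely presented by (1). It is free by Bieri's theorem~\cite{Bi}, since $G$ has cohomological dimension two.
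\end{proof}

Sections~\ref{s:words}--\ref{s:core} are devoted to the following statement, from which all the theorems of the Introduction will be deduced.

\begin{Theorem}\label{core}
Let $G$ be a hyperbolic group with a finite index subgroup $F\rtimes\Z$, where $F$ is free of finite rank. Let $H\le G$ be finitely generated. Then there are sub-mapping tori $Q_1,\dots,Q_p$ of $F\rtimes \Z$ and $Q_i$-narrow sets $X_i\subseteq\Omega$ such that the convex core of $H$ lies in a bounded neighbourhood of $\{x_0\}\cup X_1\cup\dots\cup X_p$.
\end{Theorem}

We may conjugate $H$. We may also replace $G$ by a finite index subgroup $G_1$ and $H$ by $H\cap G_1$, because $(H\cap G_1)\backslash G_1$ embeds equivariantly in $H\backslash G$ and the limit set does not change. Cyclic subgroups are quasiconvex, so we assume that $G=F\rtimes\Z$ and that $H$ is not cyclic. Then $N=H\cap F$ is nontrivial. If $H\not\le F$, we choose the stable letter in $H$. Replacing the stable letter by a power, we arrive at the following situation.

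\begin{conv}\label{normal}
We have $G=F\rtimes\langle t\rangle$ with $t^{-1}wt=\phi(w)$, and
\begin{equation}\label{flare}
10|w|\le\max(|\phi(w)|,|\phi^{-1}(w)|)\qquad\text{for all } w\in F .
\end{equation}
Either $H=\langle a_1,\dots,a_r\rangle$ or $H=\langle a_1,\dots,a_r,t\rangle$, where $a_i\in F$ and $a_1\neq1$ is cyclically reduced. These assumptions are symmetric in $t$ and $t^{-1}$. By~\eqref{flare}, no nontrivial cyclic subgroup of $F$ is commensurable with its image under $\phi$. In particular $N$ is not cyclic.

We generate $G$ by $t$ and a basis of $F$. Edges labelled by basis letters are \emph{horizontal}. We write $\Gamma$ for the graph formed by $\Omega$ and the horizontal edges of the Schreier graph.

Let $T$ be the Cayley tree of $F$. For a segment, ray or line $\ell$ in $T$, let $\phi(\ell)$ be the geodesic joining the images of its ends. Fix a bounded cancellation constant~\cite{Co} $C$ for $\phi$ and $\phi^{-1}$, large enough that both maps are $C$-Lipschitz. The \emph{trimmed image} of a segment or ray $p$ is $\phi(p)$ with $C$ edges removed at each finite end. If $p\subseteq\ell$, then the trimmed image of $p$ lies in $\phi(\ell)$. Non-overlapping subsegments of $\ell$ have non-overlapping trimmed images, and each vertex of $\ell$ is mapped to within $C$ of $\phi(\ell)$. The same holds for $\phi^{-1}$.
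\end{conv}

\begin{Lemma}\label{middle}
There is $M$ such that for every segment $e\subseteq T$ of length at least $M$ there is an edge $\varepsilon$ of $T$ with the following properties.
\begin{enumerate}
\item[(a)] Every line $\ell$ with $e\subseteq\phi(\ell)$ contains $\varepsilon$.
\item[(b)] Suppose $e\subseteq\phi(\ell)$, and a line $\ell'$ contains $\varepsilon$ and agrees with $\ell$ on one side of $\varepsilon$. Then $\phi(\ell')$ contains the extreme edge of $e$ on the corresponding side.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $m$ be a middle vertex of $e$, and let $\varepsilon$ be an edge of $\phi^{-1}(e)$ closest to $\phi^{-1}(m)$. The vertex $\phi^{-1}(m)$ is within $C$ of $\phi^{-1}(e)$, and at distance at least $(M-1)/2C$ from its ends. For large $M$ the edge $\varepsilon$ therefore survives trimming, which proves (a).

The ends of $\varepsilon$ are mapped to within $C(C+1)$ of $m$. In (b), the trimmed image of the common ray thus starts within $C(C+2)$ of $m$, and it lies in both $\phi(\ell)$ and $\phi(\ell')$. For large $M$ it contains the extreme edge of $e$.
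\end{proof}

\section{Expanding words}\label{s:words}

In this section we produce the sub-mapping tori of Theorem~\ref{core}. Put $L=10C$. A reduced word $w$ of length $L$ is \emph{expanding} if $|\phi(w)|\ge10L$.

\begin{Lemma}\label{persist}
If $v$ is a reduced word of length at most $4L$, then every subword of $\phi(v)$ of length $L$ is expanding.
\end{Lemma}

\begin{proof}
Let $w$ be such a subword. Its trimmed image under $\phi^{-1}$ is a subword of $v$, so $|\phi^{-1}(w)|\le4L+2C<10L$. Now apply~\eqref{flare}.
\end{proof}

\begin{defn}[The graph of expanding words]
Let $\mathcal D$ be the finite directed graph whose vertices are the expanding words. It has an edge from $w$ to $w'$, labelled $tu\in G$, for every reduced factorization $\phi(w)=uw'u'$ with $|w'|=L$ and $|u|,|u'|\ge C$.

By Lemma~\ref{persist} every vertex has an outgoing edge. A vertex $w$ is \emph{terminal} if no edge leaves its strongly connected component. Every vertex is joined to a terminal one by a directed path. For terminal $w$, let $Q_w\le G$ be generated by the labels of the directed closed paths at $w$.
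\end{defn}

\begin{Proposition}\label{torus}
For every terminal vertex $w$, the group $Q_w$ is a sub-mapping torus.
\end{Proposition}

\begin{proof}
Let $\mathcal D_0$ be the strongly connected component of $w$. Write $Q=Q_w$ and $P=Q\cap F$. Since $Q\not\le F$, we must show that $P$ is finitely generated and nontrivial.

Consider the graph of pairs $(g,v)$, with $g\in G$ and $v$ a vertex of $\mathcal D_0$, which has an edge $(g,v)\to(gtu,v')$ for each edge $v\to v'$ labelled $tu$. Let $\widetilde{\mathcal D}$ be the connected component of $(1,w)$. Directed closed paths generate $\pi_1(\mathcal D_0,w)$, so $Q$ acts freely on $\widetilde{\mathcal D}$ with quotient $\mathcal D_0$.

We regard $(g,v)$ as the horizontal segment from $g$ to $gv$ in the Cayley graph of $G$. Its \emph{level} is the exponent sum of $t$ in $g$. Its successors are exactly the subsegments of length $L$ of its trimmed image, one level higher. Two of them do not overlap. By induction $(1,w)$ has at least $2^j$ iterated successors at level $j$. As $P$ has at most $|\mathcal D_0|$ orbits of vertices at each level, $P$ is infinite.

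Call two vertices of $\widetilde{\mathcal D}$ \emph{adjacent} if they are the initial and terminal subsegments of a reduced segment of length $L+1$. Call the classes of the resulting equivalence relation \emph{clusters}. The successors of one vertex lie in one cluster. Two adjacent vertices have a common successor, because their trimmed images share a segment of length at least $10L-5C$. Hence the successors of all vertices of a cluster lie in a single cluster, which we call its successor. Since $\widetilde{\mathcal D}$ is connected, any two clusters at the same level have a common iterated successor.

Let $O$ be the cluster of $(1,w)$, and let $P_0\le P$ be its stabilizer. The group $P_0$ acts freely and cocompactly on the connected, locally finite adjacency graph of $O$. So it is finitely generated. Let $\tau$ be the label of a directed closed path at $w$ of length $m\ge1$. The $jm$-th successor of $O$ is $\tau^jO$. It follows that
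\[
P_0\le\tau P_0\tau^{-1}\qquad\text{and}\qquad P=\bigcup_{j\ge0}\tau^jP_0\tau^{-j}.
\]
It is well known that an automorphism of $F$ cannot map a finitely generated subgroup properly into itself. Indeed, the subgroup and its image lie in equally many subgroups of each finite index, hence in the same ones, and both are separable by M.~Hall's theorem. Therefore $P=P_0$.
\end{proof}

\section{Charts and admissible pairs}\label{s:charts}

For a set $I$ of integers we define a subgraph $U_I\subseteq\Gamma$. If $t\in H$, it is the union of the closed paths at $x_0$ labelled by the reduced words $\phi^n(a_i)$, for $n\in I$ and $1\le i\le r$. If $H\le F$, it is the union, over $n\in I$, of the cores of the components of $\Gamma$ containing $x_0t^n$. In both cases $U_I$ is finite when $I$ is. Put
\[
U_-=U_{(-\infty,0]},\qquad U_+=U_{[0,\infty)} .
\]
The aim of this section is the following almost invariance property. What matters is that $b$ does not depend on $k$.

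\begin{Proposition}\label{key}
There is a constant $b$ with the following property. For every $k\ge1$ one can assign to each nontrivial reduced word $w$ a finite set $X^k_w\subseteq\Omega$ so that:
\begin{enumerate}
\item $X^k_w$ contains the origin of every path in $U_{[-k,0]}$ labelled $w$;
\item if $\phi(w)=uw'u'$ is a reduced factorization with $w'\ne1$ and $|u|,|u'|\ge C$, then $|X^k_w\,tu\setminus X^k_{w'}|\le b|w|$.
\end{enumerate}
\end{Proposition}

We assume that $t\in H$ until the end of the proof of Lemma~\ref{short}.

\begin{defn}[Chart]
A \emph{chart} is a finite connected folded graph $Z$ with a label-preserving map to the Schreier graph of $H$. Let $\widehat Z$ be obtained from $Z$ by attaching a 2-cell along each closed path labelled by a defining relator $t^{-1}at\phi(a)^{-1}$. The edge labelled $a$ between $t^{-1}$ and $t$ is the \emph{bottom} of this cell.

Let $Z_h$ consist of all vertices and all horizontal edges of $Z$. Let $Z_0\subseteq Z_h$ consist of the origins of the $t$-edges and the bottoms of the 2-cells.
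\end{defn}

If $w$ labels a path in $Z_0$ from $z$, then $\phi(w)$ labels a path in $Z_h$ from $zt$. Consequently every line $\ell$ in $Z_0$ has an \emph{image} $\phi(\ell)$, which is a line in $Z_h$. Explicitly, lift $\ell$ to a line $\tilde\ell\subseteq T$, with a vertex $g$ lying over $z$. Then project $\phi(\tilde\ell)$ to $Z_h$ so that $\phi(g)$ goes to $zt$.

The complex $\widehat Z$ is a graph of spaces. Its vertex spaces are the components of $Z_h$, and its edge spaces are the components of $Z_0$. The attaching maps are $\pi_1$-injective, since on labels they are the identity and $\phi$.

\begin{Lemma}\label{chart}
Every finite subgraph $Y$ of the Schreier graph embeds in a chart $Z$ such that $\pi_1(\widehat Z)\to H$ is an isomorphism and $\rr(Z_h)-\rr(Z_0)\le r$.
\end{Lemma}

\begin{proof}
Enlarge $Y$ so that it is connected and contains the closed paths at $x_0$ labelled $a_1,\dots,a_r,t$. Since $H$ is finitely presented, the kernel of $\pi_1(Y)\to H$ is normally generated by finitely many loops. Write the label of each as a product, in the free group on the generators of $G$, of conjugates $gR^{\pm1}g^{-1}$ of defining relators. For each factor attach at $x_0$ a path labelled $g$ with a circle labelled $R$ at its end. Fold the result to obtain a chart $Z$.

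The graph $Y$ embeds in $Z$, since it embeds in the Schreier graph. Folding is $\pi_1$-surjective and the new circles bound 2-cells, so $\pi_1(Y)\to\pi_1(\widehat Z)$ is onto. This map kills the chosen loops, because loops with freely equal labels are homotopic in a folded graph. Hence $\pi_1(\widehat Z)\cong H$.

As $H$ is generated by $r+1$ elements,
\[
\chi(Z_h)-\chi(Z_0)=\chi(\widehat Z)\ge 1-b_1(\widehat Z)\ge-r .
\]
It remains to see that $Z_h$ has no more tree components than $Z_0$. Choose a spanning tree in the underlying graph of the graph of spaces. Root it at the vertex space containing $x_0$, which is not a tree. Assign to every other vertex space the edge space leading from it towards the root. This assignment is injective, and it takes trees to trees by $\pi_1$-injectivity.
\end{proof}

Fix $k\ge1$, and put $U=U_{[-k,0]}$ and $U'=U_{[-k,1]}$. These graphs are thick: $a_1$ is cyclically reduced, and $\langle a_1,\phi^{-1}(a_1)\rangle$ is not cyclic. Choose $Z$ as in Lemma~\ref{chart} containing $U'$, the $t$-loop at $x_0$, and the boundaries of all 2-cells whose bottoms lie in $U$. Thus $U\subseteq Z_0$. We will use:
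\begin{equation}\label{lines}
\text{every edge of $U$ lies on a line in $U$ whose image lies in $U'$.}
\end{equation}
To see this, let $K$ be generated by the $\phi^n(a_i)$ with $-k\le n\le0$. The convex hull of $K$ in $T$ projects onto $U$, and it has no vertices of degree one because $a_1$ is cyclically reduced. The image of a line in this hull lies in the convex hull of $\phi(K)$, which projects into $U'$.

\begin{defn}[Admissible pair]
A pair $S_0\subseteq S$ of thick subgraphs of $Z_h$ is \emph{admissible} if:
\begin{enumerate}
\item $U\subseteq S_0\subseteq Z_0$ and $U'\subseteq S$;
\item the image of every line in $S_0$ lies in $S$;
\item $\rr(S)-\rr(S_0)\le r$.
\end{enumerate}
\end{defn}

Suppose the images of all lines in a thick graph $S_0\subseteq Z_0$ lie in a graph $S'$. Then they lie in the thick core of $S'$. Indeed, each line in $S_0$ branches off from another one, so its image does too, and the image cannot be a circle component of the core of $S'$. In particular, the thick cores of $Z_0$ and $Z_h$ form an admissible pair.

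\begin{Lemma}\label{short}
Let $S_0\subseteq S$ be an admissible pair in which $S$ has the least possible number of edges. Then at most $3rM+\sum_i|\phi(a_i)|$ edges of $S$ lie outside $S_0$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{arcs}, at most $3r$ arcs of $S$ lie outside $S_0$. Those contained in $U'$ share no edge with $U$, so their total length is at most $\sum_i|\phi(a_i)|$. It suffices to show that each of the others is shorter than $M$.

Suppose $e$ is an arc of length at least $M$ which lies neither in $S_0$ nor in $U'$. Then $e$ shares no edge with these graphs. Let $S'$ be the thick core of the graph obtained from $S$ by deleting the interior of $e$. It contains $S_0$ and $U'$, and $\rr(S')=\rr(S)-1$. If no line in $S_0$ has image passing through $e$, then $S_0\subseteq S'$ is a smaller admissible pair. So we may assume that such a line $\ell$ exists.

\medskip\noindent{\bf Claim.} There is an edge $\varepsilon$ of $S_0$, not in $U$, which lies on every line in $S_0$ whose image passes through $e$.

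\medskip
Lift $e$ to a segment $\tilde e\subseteq T$ starting at $1$. Let $\tilde\varepsilon$ be the edge given by Lemma~\ref{middle}, and let $g$ be its origin. A line in $S_0$ whose image passes through $e$ has a lift whose image contains $\tilde e$. By part (a) this lift contains $\tilde\varepsilon$. If $z$ is the vertex under $g$, then the path in $Z_h$ from $zt$ labelled $\phi(g)^{-1}$ ends at the origin of $e$. Since $Z$ is folded, this determines $z$. So the edge $\varepsilon$ under $\tilde\varepsilon$ is the same for all such lines.

Suppose that $\varepsilon\subseteq U$. By~\eqref{lines} there is a line $\ell'$ in $U$ through $\varepsilon$ whose image lies in $U'$. Orient $\ell$ and $\ell'$ so that they cross $\varepsilon$ in the same direction, and lift both through $\tilde\varepsilon$. Let $\ell''$ follow $\ell$ up to $\varepsilon$ and $\ell'$ afterwards. This is a line in $S_0$. By part (b) of Lemma~\ref{middle}, the image of its lift contains the first edge of $\tilde e$. Since $\phi(\ell'')$ is a line in $S$ and $e$ is an arc, it contains all of $\tilde e$. Applying (b) to $\ell''$ and $\ell'$, we find that $\phi(\ell')$ contains the last edge of $e$. This is impossible, since $\phi(\ell')\subseteq U'$. The Claim is proved.

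\medskip
Let $S_0'$ be the thick core of $S_0-\varepsilon$. It contains $U$, the images of its lines lie in $S'$, and $\rr(S_0')\ge\rr(S_0)-1$. Thus $S_0'\subseteq S'$ is a smaller admissible pair, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
If $t\in H$, take $S_0\subseteq S$ from Lemma~\ref{short}. If $H\le F$, take $S_0=U_{[-k,0]}$ and $S=U_{[-k,1]}$. In either case the image of every line in $S_0$ lies in $S$. Also, the number of edges of $S$ outside $S_0$ is at most a constant $b/2$ independent of $k$.

Let $X^k_w$ be the image in $\Omega$ of the set of origins of paths in $S$ labelled $w$. Part (1) is clear. Since $S$ is folded, at most $b|w|$ of these paths are not contained in $S_0$. A path in $S_0$ from $z$ labelled $w$ extends to a line in $S_0$. The image of this line contains the path from $ztu$ labelled $w'$. This gives (2).
\end{proof}

\section{The convex core}\label{s:core}

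Call a reduced word $v$ of length $4L$ \emph{forward} if $|\phi(v)|\ge2L$, and \emph{backward} if $|\phi^{-1}(v)|\ge2L$. By~\eqref{flare} every such word is forward or backward.

\begin{Lemma}\label{narrow}
There are sub-mapping tori $Q_1,\dots,Q_p$, $Q_i$-narrow sets $X_i\subseteq\Omega$, and a bounded neighbourhood $Y$ of $\{x_0\}\cup X_1\cup\dots\cup X_p$ which contains:
\begin{enumerate}
\item every path in $U_-$ with forward label;
\item every path in $U_+$ with backward label;
\item the graph $U_-\cap U_+$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Pass to a subsequence of the values of $k$ along which $X^k_w$ converges pointwise to a set $X_w$, for every terminal vertex $w$ of $\mathcal D$. If $q$ labels a directed closed path of length $j$ at $w$, then Proposition~\ref{key} gives $|X_w^kq\setminus X^k_w|\le jbL$. So $X_w$ is $Q_w$-narrow, and $Q_w$ is a sub-mapping torus by Proposition~\ref{torus}.

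Let $v$ be a forward word. There is a reduced factorization $\phi(v)=uw'u'$ with $|w'|=L$ and $|u|,|u'|\ge C$, and $w'$ is expanding by Lemma~\ref{persist}. Follow a directed path from $w'$ to a terminal vertex $w$. We obtain $g\in G$ such that $|X^k_vg\setminus X^k_w|$ is bounded independently of $k$. Hence all but finitely many origins $x$ of paths in $U_-$ labelled $v$ satisfy $xg\in X_w$. This gives (1). Replacing $t$ by $t^{-1}$ gives further narrow sets and (2).

If $H\le F$, then $U_-\cap U_+$ is finite, and (3) is clear. Suppose $t\in H$. Glue $U_-$ and $U_+$ along the component of $U_-\cap U_+$ containing $x_0$. The resulting connected graph immerses in $\Gamma$. The immersion is $\pi_1$-surjective, since the $\phi^n(a_i)$ generate $N=\pi_1(\Gamma,x_0)$. So it is an embedding, and $U_-\cap U_+$ is connected. By (1) and (2), every reduced path of length $4L$ in $U_-\cap U_+$ lies in $Y$. So $U_-\cap U_+$ lies within $4L$ of $Y$, and we enlarge $Y$ accordingly.
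\end{proof}

By (3), a reduced path in $U_-\cup U_+$ which misses $Y$ lies in $U_-$ or in $U_+$. Cutting its label $v$ into pieces of length $4L$ and a remainder, we obtain
\begin{equation}\label{contract}
\begin{aligned}
|\phi(v)|&\le|v|/2+4LC&&\text{if the path lies in } U_-,\\
|\phi^{-1}(v)|&\le|v|/2+4LC&&\text{if the path lies in } U_+ .
\end{aligned}
\end{equation}

Each coset $t^nF$ spans a horizontal tree in the Cayley graph of $G$, and right multiplication by $t$ maps it to the next one by $\phi$. The \emph{ladder} of a ray or line in one of these trees is the union of its iterated images under $\phi^{\pm1}$. Ladders are uniformly quasiconvex in $G$. This is Mitra's argument~\cite{Mi1}: by bounded cancellation, nearest point projection within each tree is a uniformly coarsely Lipschitz retraction of $G$ onto the ladder.

\begin{proof}[Proof of Theorem~\ref{core}]
The subgroup $N$ is non-elementary and normal in $H$, so it has the same limit set as $H$. The pairs of fixed points of nontrivial elements of $N$ are dense among pairs of limit points~\cite[8.2.G]{Gr}. So let $1\ne h\in N$, let $\gamma$ be a geodesic line joining the fixed points of $h$, and let $y\in\gamma$. It suffices to bound the distance from the image of $y$ in $\Omega$ to $Y$. All constants below are independent of $h$ and $y$.

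Let $\ell_n$ be the axis of $h$ in the tree $t^nF$. It projects into $U_-\cup U_+$. The lines $\ell_n$ form an $h$-invariant ladder, so $y$ is within a bounded distance of a vertex $y'$ of some $\ell_n$. Let $R$ be the distance from the image of $y'$ to $Y$, and suppose that $R$ is large. Let $j$ be the largest integer with
\[
2^{j+2}+3(C+1)(j+1)<R .
\]
This choice ensures that the segments $q_i$ below project to paths missing $Y$.

Let $q_0=[c_0,d_0]\subseteq\ell_n$ be the segment of length $2^{j+1}$ centred at $y'$. By the symmetry between $t$ and $t^{-1}$ we may assume that it projects into $U_+$. Define $q_{i+1}=[c_{i+1},d_{i+1}]\subseteq\ell_{n-i-1}$ by taking the vertices of $\ell_{n-i-1}$ nearest to $c_it^{-1}$ and $d_it^{-1}$ in their horizontal tree. Consecutive points $c_i$ are at distance at most $C+1$, and so are consecutive points $d_i$.

Put $\kappa=4LC+2C^2$. Suppose that $q_i$ projects into $U_+$ and that $|q_i|>4\kappa$. By~\eqref{contract},
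\[
|q_{i+1}|\le|q_i|/2+\kappa\le\tfrac34|q_i| .
\]
If $q_{i+1}$ projected into $U_-$, then~\eqref{contract} would give $|q_i|\le|q_{i+1}|/2+\kappa<|q_i|$. So $q_{i+1}$ also projects into $U_+$. It follows that $|q_m|\le4\kappa$ for some $m\le3(j+1)$.

Let $\beta$ be the path through $c_0,\dots,c_m$, along $q_m$, and back through $d_m,\dots,d_0$. Its length is $O(j)$. The group $F$ is at most exponentially distorted, so $d(y',c_0)$ is bounded below by a linear function of $j$ with positive slope. Moreover
\[
d(y',c_i)\ge\max\bigl(i,\ d(y',c_0)-(C+1)i\bigr)\ge d(y',c_0)/(C+2),
\]
and likewise for $d_i$. So the distance from $y'$ to $\beta$ grows linearly in $j$. By hyperbolicity, a geodesic $\sigma$ of $G$ from $c_0$ to $d_0$ lies within $O(\log j)$ of $\beta$. Hence $d(y',\sigma)$ tends to infinity with $j$.

Let $\mathcal L$ and $\mathcal L'$ be the ladders of the two rays of $\ell_n$ outside $q_0$. Their distances from $y'$ also tend to infinity with $j$. Indeed, suppose a point of $\mathcal L$ is within $D$ of $y'$. Move it to the tree $t^nF$ by a power of $t$ of size at most $D$. The new point lies within a horizontal distance, bounded in terms of $D$, of both $y'$ and the ray. So $2^j$ is bounded in terms of $D$.

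Finally, $\mathcal L$ and $\mathcal L'$ are uniformly quasiconvex, contain $c_0$ and $d_0$ respectively, and accumulate at the two ends of $\gamma$. So $\gamma$ lies in a bounded neighbourhood of $\mathcal L\cup\sigma\cup\mathcal L'$. Since $y'$ is close to $\gamma$, this bounds $j$, and hence $R$.
\end{proof}

\section{Periodic ends}

We now show that narrow sets are periodic when point stabilizers are finitely generated.

\begin{Proposition}\label{ends}
Let $Q$ be a finitely presented group, acting transitively on an infinite set $\Omega$ with finitely generated stabilizers. Let $X\subseteq\Omega$ be $Q$-narrow, and let $x_0\in\Omega$. Then $X$ is the union of a finite set and finitely many disjoint connected periodic ends, none containing $x_0$.

For each of these ends $W$, with shift $\theta$, there are a vertex $x\in W$, a path in $W$ from $x$ to $\theta x$ with label $s$, and a finitely generated subgroup $A\le Q$ such that:
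\begin{enumerate}
\item $A$ fixes every $\theta^nx$, and contains the labels of all closed paths in $W$ at $x$;
\item $sAs^{-1}\le A$, and $A$ is a semi-fibre of $\langle A,s\rangle$;
\item $\langle A,s\rangle$ has finite index in $Q$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\Sigma$ be the covering of a finite presentation complex of $Q$ with vertex set $\Omega$. Let $X_k\to X$ be finite sets with at most $B$ boundary edges each. Then $X$ has at most $B$ boundary edges. Choose a finite connected subgraph $Y$ which contains them and $x_0$, and which carries $\pi_1(\Sigma)$.

Each of the finitely many components of the graph spanned by $\Omega\setminus Y$ lies in $X$ or is disjoint from $X$. An infinite component inside $X$ contains a boundary edge of $X_k$ for all large $k$. So there are at most $B$ of them. Enlarge $Y$ so that their number is maximal. Then each of them is one-ended. It suffices to find, in each such component $E$, a periodic end with finite complement.

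\smallskip\emph{Step 1: cuts of bounded size.} Given $R\ge1$, take $k$ such that $X_k$ contains all vertices of $E$ within $R$ of $Y$. Let $E'$ be the infinite component of $E\setminus X_k$. Let $W$ be the complement of the component of $\Omega\setminus E'$ containing $Y$. Then $W$ is a cofinite subset of $E$, at distance more than $R$ from $Y$. Both $W$ and its complement are connected. The boundary edges of $W$ are boundary edges of $X_k$, so there are at most $B$ of them.

Let $\nu$ be the union of these edges and the closed 2-cells containing them. Then $\nu$ is connected. For otherwise the boundary edges in one component of $\nu$ would form a mod~$2$ cocycle vanishing on $Y$, hence a coboundary. But deleting a proper subset of the boundary edges of $W$ does not disconnect the graph. Thus there are only finitely many possibilities for the labelled complex $\nu$ with its subset $\nu\cap W$. Call this the \emph{type} of $W$.

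\smallskip\emph{Step 2: the type determines $W$.} Let $\Sigma_W$ and $\Sigma'$ be the unions of $\nu$ with the full subcomplexes on $W$ and on $\Omega\setminus W$ respectively. They cover $\Sigma$ and meet in $\nu$. Fix $x\in\nu\cap W$, and let $A\le Q$ be the group of labels of closed paths in $\nu$ at $x$. It is finitely generated.

By van Kampen's theorem, $\pi_1(\Sigma,x)$ is the amalgam over $A$ of the images of $\pi_1(\Sigma_W)$ and $\pi_1(\Sigma')$. The second image is the whole group, because $Y\subseteq\Sigma'$. So the first image is $A$. Hence $\Sigma_W$ lifts injectively to the covering corresponding to $A$. There $W$ consists of the vertices that can be reached from $\nu\cap W$ without crossing the lifted boundary edges. This description depends only on the type.

\smallskip\emph{Step 3: the shift.} Letting $R\to\infty$, we find $W$ and $W'$ of the same type such that all vertices of $\Sigma_{W'}$ lie in $W$. By Step~2 there is a label-preserving isomorphism $\theta:\Sigma_W\to\Sigma_{W'}$ with $\theta(W)=W'$. All neighbours of $W'$ lie in $W$, so $\theta$ strictly increases the distance from $\Omega\setminus W$. Therefore the finite sets $W_n=\theta^n(W\setminus W')$ partition $W$ and make it a periodic end.

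Part (1) is now clear. Let $s$ label a path in $W$ from $x$ to $\theta x$. Since $\theta$ takes closed paths in $\Sigma_W$ at $x$ to closed paths in $\Sigma_W$ at $\theta x$, we have $sAs^{-1}\le A$. The points $xs^n=\theta^nx$ are distinct, so no nontrivial power of $s$ lies in $A$. This proves (2).

For $y\in W$, a given word labels a path in $W$ from $\theta^ny$ for all large $n$. This defines an action of $Q$ on the finite set of $\theta$-orbits in $W$. If $q$ fixes the orbit of $x$, then $s^nqs^{-n'}$ labels a closed path in $W$ at $x$ for some $n,n'\ge0$. So $q\in\langle A,s\rangle$, which proves (3).
\end{proof}

\begin{Lemma}\label{easy}
Let $H$ and $Q$ be subgroups of a hyperbolic group, where $Q$ is not virtually cyclic. Suppose that $H\cap Q$ has infinite index in $Q$ and contains a virtual semi-fibre $A$ of $Q$. Then $H$ is not quasiconvex.
\end{Lemma}

\begin{proof}
Let $s$ be the stable letter. For $n\ge1$ the group $\langle A,s^n\rangle$ has finite index in $Q$, so $s^n\notin H$. The cosets $Hs^n$ are therefore distinct, while the infinite group $A$ lies in $s^{-n}Hs^n$ for every $n\ge0$. By~\cite{GMRS} this cannot happen for a quasiconvex subgroup.
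\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $H$ has finite index, then $\Omega$ is finite and there is nothing to prove. Otherwise apply Theorem~\ref{core}, using Proposition~\ref{facts}(4). By Proposition~\ref{facts}(3), each $Q_i$ has finite index in $G$.

Write $G=Q_iJ_i$ with $J_i$ finite and $1\in J_i$. For $g\in G$ and $f\in J_i$ we have $fg=qf'$ with $q\in Q_i$ and $f'\in J_i$. It follows that $X_iJ_i$ is $G$-narrow, and so is $X=\bigcup_iX_iJ_i$. A narrow set has finitely many boundary edges. So every bounded neighbourhood of $X\cup\{x_0\}$ differs from $X$ by a finite set.

By Proposition~\ref{ends}, $X$ is the union of a finite set and finitely many periodic ends. To prove (1), it remains to show that each such end $W$ lies in a bounded neighbourhood of the convex core. The corresponding group $A$ is infinite, so it contains an element $a$ of infinite order. Write $\theta^nx=Hg_n$. Then $g_nag_n^{-1}\in H$, and a geodesic joining the fixed points of this element passes within a bounded distance of $g_n$. Finally, every vertex of $W$ is within a bounded distance of some $\theta^nx$.

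If $H$ is not quasiconvex, then $X$ is infinite and there is at least one end. The group $g_0Ag_0^{-1}\le H$ is then a virtual semi-fibre of $G$. The converse in (2) is Lemma~\ref{easy}.
\end{proof}

\section{Solving the membership problem}

Let $G$ be as in Theorem~\ref{A}, with a fixed finite generating set. Let $\delta$ be an integer such that geodesic triangles in its Cayley graph are $\delta$-thin. Put $c=2\delta+1$ and $\lambda=1+4c$. For a labelled path $p$, let $|p|_G$ be the word length of the element represented by its label.

By the local-to-global property of quasigeodesics~\cite[Chapter~3]{CDP}, there is a constant $K$ with the following property. If $|p|_G=0$, and $|q|\le\lambda|q|_G$ for every subpath $q$ of $p$ of length at most $K$, then $p$ has length zero.

\begin{defn}[Taut graph]
A graph $\Theta$ labelled by the generators of $G$ is \emph{taut} if, for every path $p$ of length at most $K$, there is a path $p'$ with the same endpoints such that the labels of $p$ and $p'$ are equal in $G$ and $|p'|\le\lambda|p|_G$.

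Let $\widehat\Theta$ be obtained from $\Theta$ by attaching a 2-cell along every closed path of length at most $(\lambda+1)K$ whose label is trivial in $G$.
\end{defn}

One can decide whether an eventually periodic graph is taut. Indeed, the word problem of $G$ is solvable, and up to shifts only finitely many balls of radius $\lambda K$ have to be inspected.

\begin{Lemma}\label{sound}
In a taut graph $\Theta$, every path whose label is trivial in $G$ is closed and is null-homotopic in $\widehat\Theta$.
\end{Lemma}

\begin{proof}
Take a shortest path $p$ homotopic to the given one in $\widehat\Theta$, relative to its endpoints. Its label is trivial in $G$. By tautness, every subpath $q$ of length at most $K$ satisfies $|q|\le\lambda|q|_G$, as otherwise $p$ could be shortened across a 2-cell. So $p$ has length zero.
\end{proof}

\begin{Lemma}\label{complete}
Let $H\le G$ be finitely generated, and let $\Theta_R$ be the subgraph of the Schreier graph spanned by the $R$-neighbourhood of the convex core. For all large $R$ the graph $\Theta_R$ is eventually periodic and taut.
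\end{Lemma}

\begin{proof}
It is eventually periodic by Theorem~\ref{B}. The preimage $V\subseteq G$ of the convex core is $k$-quasiconvex for some $k$. Let $R\ge k+c$, and let $y\ne y'$ lie within $R$ of $V$. Move each of them $c$ steps towards $V$, stopping if $V$ is reached. Since quadrilaterals are $2\delta$-thin, a geodesic between the new points stays within $R-c+2\delta$ of $V$. So $y$ and $y'$ are joined inside the $R$-neighbourhood of $V$ by a path of length at most $d(y,y')+4c\le\lambda d(y,y')$. Apply this to the ends of a lift of a path in $\Theta_R$.
\end{proof}

We are now ready to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $H=\langle h_1,\dots,h_r\rangle$, where the $h_i$ are given as words.

\smallskip\emph{Membership.} Given a word $g$, we run two procedures in parallel. The first lists the products of the $h_i^{\pm1}$, and stops when one of them equals $g$ in $G$. The second lists the eventually periodic graphs with a base vertex. It stops on finding a taut one in which each $h_i$ labels a closed path at the base vertex, and $g$ labels a path from the base vertex that is not closed.

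If $g\in H$, the first procedure stops. The second does not, since the graph it found would contain a non-closed path with trivial label, contrary to Lemma~\ref{sound}. If $g\notin H$, the first procedure does not stop. The second does, because $\Theta_R$ has the required properties for large $R$ by Lemma~\ref{complete}.

\smallskip\emph{Presentations.} We search for the following finite data:
\begin{enumerate}
\item a taut eventually periodic graph $\Theta$, with closed paths $p_i$ labelled $h_i$ at a base vertex;
\item a finitely presented group $\Pi$ on generators $y_1,\dots,y_r$, whose defining relations are satisfied by $h_1,\dots,h_r$;
\item for each periodic end $W$, a finitely presented group $A_W$, an endomorphism $\alpha_W$ of $A_W$, and a homomorphism $\iota_W:A_W\to\Pi$;
\item a weight $\omega(e)$ for each edge $e$. The weight lies in $A_W$ if $e\subseteq W$, in which case $\omega(\theta e)=\alpha_W(\omega(e))$. For the remaining edges it lies in $\Pi$.
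\end{enumerate}
Weights of paths are products of weights of edges and their inverses, and they are read in $\Pi$ by means of the maps $\iota_W$. We impose three conditions. The boundary of a 2-cell of $\widehat\Theta$ lying in an end $W$ has trivial weight in $A_W$. The boundary of any other 2-cell has trivial weight in $\Pi$. The path $p_i$ has weight $y_i$.

The first condition need only be checked for cells meeting $W_0$, since $\alpha_W$ is a homomorphism. So the validity of the data amounts to finitely many equalities in finitely presented groups, and valid data can be enumerated.

Valid data give a homomorphism $\pi_1(\widehat\Theta)\to\Pi$ taking $p_i$ to $y_i$. By Lemma~\ref{sound}, every relation between the $h_i$ then holds between the $y_i$. So $\Pi$ is a presentation of $H$.

It remains to see that valid data exist. Take $\Theta=\Theta_R$ with $R$ large and with the ends supplied by Proposition~\ref{ends}. Take $\Pi=H$. For an end $W$, let $x,s,A$ be as in that proposition, and let $\sigma$ be the path from $x$ to $\theta x$ labelled $s$. Put $A_W=A$ and $\alpha_W(a)=sas^{-1}$. The groups $H$ and $A$ are finitely presented by Proposition~\ref{facts}(1).

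Choose paths $\pi_y$ in $W$ from $x$ to each $y\in W$, with $\pi_{\theta y}=\sigma\cdot\theta(\pi_y)$. Give an edge $e\subseteq W$ from $y$ to $y'$ the weight in $A$ represented by the label of $\pi_ye\pi_{y'}^{-1}$. Then $\omega(\theta e)=\alpha_W(\omega(e))$.

Next fix a path $\eta_W$ from $x_0$ to $x$, and let $\iota_W$ be conjugation by its label. Choose paths $\pi'_y$ from $x_0$ to all vertices $y$, with $\pi'_{x_0}$ trivial and $\pi'_y=\eta_W\pi_y$ for $y\in W$. Give each remaining edge $e$ the weight in $H$ represented by the label of $\pi'_ye(\pi'_{y'})^{-1}$. The weight of a closed path is now a conjugate of its label, and equals its label if the path is based at $x_0$. So all three conditions hold.
\end{proof}

\section{Reducible automorphisms}

To prove Theorem~\ref{C} we apply Proposition~\ref{ends} to sub-mapping tori of infinite index. This requires a finiteness statement, which we also obtain from charts.

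\begin{Lemma}\label{stab}
Let $G$ and $H$ be as in Convention~\ref{normal}, and let $Q=P\rtimes\langle\tau\rangle$ be a sub-mapping torus. Then all point stabilizers for the action of $Q$ on $\Omega$ are finitely generated, and only finitely many orbits are finite.
\end{Lemma}

\begin{proof}
The stabilizer of $x=Hg$ is conjugate to $J_x=H\cap gQg^{-1}$. If $H\le F$, this group is finitely generated by Howson's theorem and has infinite index in $gQg^{-1}$. So let $t\in H$. Replacing $t$ by a power and passing to the corresponding subgroups of $G$ and $H$ does not change $\Omega$. Thus we may assume that $G=FQ$.

Let $Z$ be a chart as in Lemma~\ref{chart}. Each $J_x$ acts on the Bass--Serre tree of the graph of spaces $\widehat Z$. Take one point $x$ from each $Q$-orbit, form the quotient graphs of groups, and delete all vertices and edges with trivial groups. The fundamental group of each remaining component is a free factor of some $J_x$. We call these free factors and their conjugates in $J_x$ \emph{visible} in $Z$.

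Let $V\le F$ be a vertex or edge group of $\widehat Z$. The vertices or edges lying over it correspond to the double cosets in $V\backslash G/Q=V\backslash F/P$, and their groups are conjugate to the intersections $V\cap fPf^{-1}$. Let $\Gamma_P$ be the Stallings graph of $P$. By~\cite{St}, the remaining vertices and edges therefore correspond to the non-contractible components of the pullbacks $Z_h\times\Gamma_P$ and $Z_0\times\Gamma_P$. In particular there are finitely many of them, and visible factors are finitely generated.

If the orbit of $x$ is finite, then $J_x$ has finite index in $gQg^{-1}$. So $J_x$ is not free, and it has a visible factor. Hence there are finitely many finite orbits.

The Euler characteristics of the remaining components add up to
\[
\rr(Z_0\times\Gamma_P)-\rr(Z_h\times\Gamma_P).
\]
By Lemma~\ref{arcs}, the thick core of $Z_0$ is obtained from that of $Z_h$ by deleting at most $3r$ edges and passing to the thick core. Each deletion removes at most $n_P$ edges from the pullback, where $n_P$ is the number of edges of $\Gamma_P$. So the sum is at least $-3rn_P$. Its terms are nonpositive by Proposition~\ref{facts}(1). Thus every visible factor has $\chi\ge-3rn_P$, whatever the chart.

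If $J_x\cap F=1$, then $J_x$ is cyclic. Otherwise write $J_x=\langle J_x\cap F,\tau'\rangle$. Let $E$ be any finite subset of $J_x\cap F$ which contains some $u\ne1$ together with $\tau'^{-1}u\tau'$. Choose a chart containing the horizontal closed paths at $x_0$ that represent $E$. Then $E$ lies in a visible factor. Since free factors are malnormal, this factor contains $\tau'$. So every finite subset of $J_x$ lies in a finitely generated free factor with $\chi\ge-3rn_P$.

If $J_x$ were not finitely generated, there would be a strictly ascending infinite chain $L_1<L_2<\cdots$ of such free factors. By the Kurosh theorem $L_{i+1}=L_i\ast L_i'$, with $L_i'$ finitely generated and nontrivial. Hence
\[
\chi(L_{i+1})=\chi(L_i)+\chi(L'_i)-1\le\chi(L_i)-1,
\]
which contradicts the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
One implication is Lemma~\ref{easy}. Suppose that $H$ is not quasiconvex. We may assume that Convention~\ref{normal} holds. By Theorem~\ref{core} there are a sub-mapping torus $Q$ and an infinite $Q$-narrow set $X$, say the limit of finite sets $X_k$ with at most $B$ boundary edges.

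Every infinite $Q$-orbit that meets $X_k$ contains a boundary edge of $X_k$. So $X$ meets at most $B$ infinite orbits. By Lemma~\ref{stab} it has infinite intersection with one of them, and Proposition~\ref{ends} applies to that orbit. We obtain a point $Hg$ with infinite $Q$-orbit which is fixed by a virtual semi-fibre of $Q$. The sub-mapping torus $gQg^{-1}$ has the required properties.
\end{proof}

\end{document}
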